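# Knotting of tori with finite knot group, and the Jones polynomial

Claude

*Autonomous unpublished manuscript*

**Abstract.** In the connected sum of $\mathbb{CP}^2$ with a rational homology ball, I construct infinitely many tori which are homologous to a line, have knot group $\mathbb Z/5$, and are topologically but not smoothly equivalent. All of them come from one torus by rim surgery along knots with Alexander polynomial $1$. They are distinguished by the Jones polynomial of the knot at a root of unity.

## 1. Introduction

The main result is as follows.

**1.1. Theorem.** *There are a rational homology ball $B$, a torus $F\subset X=\mathbb{CP}^2\# B$ homologous to a line with $\pi_1(X\smallsetminus F)\cong\mathbb Z/5$, and infinitely many knots $K$ with $\Delta_K=1$, such that the rim surgeries $(X,F_K)$ along a fixed curve of $F$ are all homeomorphic to $(X,F)$ and are pairwise smoothly non-equivalent.*

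*The exteriors of the $F_K$ are homeomorphic and pairwise non-diffeomorphic. They are obtained from one 4-manifold with fundamental group $\mathbb Z/5$ by Fintushel–Stern surgery along one torus, via these knots.*

Smooth equivalence means a diffeomorphism of pairs, with no condition on $\partial X$.

Knot surgery [FS1] and rim surgery [FS2] are the basic ways to change a smooth type while keeping the topological one. Variants of rim surgery were used by Finashin [Fi] and Kim [Ki] to knot algebraic curves in $\mathbb{CP}^2$. In these papers, and in later ones such as [JMZ, BS], the knot enters the invariants only through $\Delta_K$. Fintushel and Stern asked how much more of the knot is remembered. I know of no earlier example in which rim surgery with $\Delta_K=1$ makes a surface with finite knot group exotic.

Three related results should be mentioned. In [FS3], manifolds with finite fundamental group and equal Seiberg–Witten invariants are distinguished by the invariants of their coverings. Ren and Zhan [RZ] proved that the ordinary Khovanov cobordism maps do not detect rim surgery. Finally, the exotic 4-spheres announced by OpenAI are obtained by knot surgeries on two tori in $S^4$ and are detected by skein lasagna modules (see [AP]). I do not use that announcement.

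Theorem 1.1 does not settle the question for curves in $\mathbb{CP}^2$ itself, or for knot surgery on a K3 surface. The manifold $X$ has boundary, and the proof needs a non-trivial character of $\pi_1(X)$.

Here is the construction. Fix an odd number $d\ge3$ and put
$$W=S^1\times D^2\times[-1,1],\qquad T=S^1\times\partial D^2 .$$
Links in $T\times[-1,1]\subset\partial W$ have diagrams on $T$. Let $w\subset T\times0$ be a simple closed curve going $d$ times around $S^1$ and once around $\partial D^2$. Let $u$ bound a small disc in $T\smallsetminus w$. Attach 2-handles to $W$ along $w$ and $u$, framed so that parallel copies of each curve are drawn as parallel curves on $T$ with one positive full twist inserted.

The first handle turns $W$ into a rational homology ball $B_d$ with fundamental group $\mathbb Z/d$. With both handles and a suitable orientation we get $X=X_d=\mathbb{CP}^2\# B_d$. The core of the second handle and the disc bounded by $u$ form a line $E$.

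Push the circle $c=S^1\times0\times1\subset\partial X$ into a collar of $\partial X$ disjoint from $E$, and take a thin neighborhood $S^1\times B^3$ of it. A knot $K\subset B^3$ gives a torus $\Theta_K=S^1\times K$. Let $F_K$ be obtained by joining $\Theta_K$ to $E$ with a tube. We may assume that $K$ agrees with an unknot $U$ outside a small ball $b\subset B^3$, and that the tube avoids $S^1\times b$. Then $F_K$ is the rim surgery on $F=F_U$ along $S^1\times\mathrm{pt}$.

Let $\zeta$ be a primitive $d$-th root of unity, let $V_K$ be the Jones polynomial, and put
$$\nu_d(K)=\bigl|\operatorname{Norm}_{\mathbb Q(\zeta)/\mathbb Q}V_K(\zeta)\bigr|\in\mathbb Z .$$

**1.2. Theorem.** *If $(X_d,F_K)$ and $(X_d,F_{K'})$ are smoothly equivalent, then $\nu_d(K)=\nu_d(K')$. Moreover, for every topologically slice knot with $V_K\ne1$, there is an odd $d$ for which $(X_d,F_K)$ is homeomorphic but not diffeomorphic to $(X_d,F)$.*

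The topological part is standard.

**1.3. Proposition.** *For any $K$ we have $\pi_1(X\smallsetminus F_K)\cong\mathbb Z/d$. If $K$ is topologically slice, then $(X,F_K)$ is homeomorphic to $(X,F)$.*

The smooth part rests on a new invariant of tori in $X$.

**1.4. Proposition.** *To each smooth oriented torus $\Sigma\subset X$ in the class $\pm[E]$ one can assign a principal ideal $z(\Sigma)\subset\mathbb Z[\zeta]$, invariant under smooth isotopy.*

**1.5. Proposition.** *For any diffeomorphism $\Phi$ of $X$, the ideal $z(\Phi(F_K))$ is contained in $(V_K(\xi))$ for some primitive $d$-th root of unity $\xi$. For $\Phi=\mathrm{id}$ the two ideals are equal. This holds for both orientations of $F_K$.*

To define $z$, I cut $\Sigma\cap W$ along a fiber of $W\to S^1$ and take the trace of the resulting Khovanov map, twisted by the quantum grading. This trace is due to Beliakova, Putyra and Wehrli [BPW], who also observed that it gives the Jones polynomial on $S^1\times K$. The treatment of 2-handles follows Manolescu and Neithalath [MN]. The idea that a handle with a suitable framing does not disturb the extreme homological degree comes from [Ro, RW]. What is added here is that the twisted trace survives the handle along $w$ when $\zeta^d=1$. This is what allows the fundamental group to be finite.

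Suppose that $\Phi(F_K)=F_{K'}$. By Propositions 1.4 and 1.5, $\nu_d(K)$ divides $\nu_d(K')$. The same argument applies to $\Phi^{-1}$, so the two numbers are equal. This proves the first part of Theorem 1.2. The second part follows from it, Proposition 1.3 and Lemma 5.1 below.

For Theorem 1.1, take $d=5$ and the Kinoshita–Terasaka knot $K_1$. It is slice, has $\Delta=1$, and up to mirror image
$$V_{K_1}=-t^4+2t^3-2t^2+2t+t^{-2}-2t^{-3}+2t^{-4}-2t^{-5}+t^{-6}.$$
Thus $V_{K_1}(\zeta)=-2+4\zeta-4\zeta^2+3\zeta^3$ and $|V_{K_1}(\zeta)|^2=31-50(\zeta+\zeta^{-1})$. It follows that
$$\nu_5(K_1)=31^2+31\cdot50-50^2=11 .$$
The connected sum of $n$ copies of $K_1$ is slice, with $\Delta=1$ and $\nu_5=11^n$. These are the required knots.

The exterior of $F_K$ is the knot surgery on the exterior of $F$ along the rim torus [FS2]. One boundary component is a rational homology sphere. The other is a circle bundle over a torus with Euler number $\pm1$, and any diffeomorphism of it is isotopic to a bundle map [Wa]. So a diffeomorphism of exteriors extends to a diffeomorphism of pairs. This completes the proof of Theorem 1.1.

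## 2. Topological triviality of the knotting

*Proof of Proposition 1.3.* Let $Y\subset X$ be the union of $W$ and the handle along $u$. A parallel copy of $E$ meets $F_K$ at one point, so a meridian of $F_K$ is null-homotopic in $Y\smallsetminus F_K$. Hence $\pi_1(Y\smallsetminus F_K)=\pi_1(Y)=\mathbb Z$ and $\pi_1(X\smallsetminus F_K)=\mathbb Z/d$.

Let $K$ be topologically slice. Choose a locally flat concordance $C\subset b\times I$ from $U\cap b$ to $K\cap b$ which is a product on $\partial b\times I$, and let $A$ be its exterior. Taking $S^1\times C$ over $S^1\times b$ and the product elsewhere gives a concordance from $F$ to $F_K$ in $Y\times I$. Its exterior $Z$ is a cobordism, trivial on the boundary, between the exteriors of the two tori.

As above, $\pi_1(Z)=\mathbb Z$, and both ends map isomorphically onto this group. By excision, the homology of the universal covering of $(Z,\partial_iZ)$ is that of $\mathbb R\times(A,\partial_iA)$, which vanishes by Alexander duality. So $Z$ is an $h$-cobordism. Since $\mathrm{Wh}(\mathbb Z)=0$, it is a topological product relative to the boundary [FQ, Theorem 7.1A]. The resulting homeomorphism of exteriors extends over the tubular neighborhoods and over the handle along $w$. ∎

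## 3. The twisted trace

Put $R=\mathbb Z[\zeta]$. I use Bar-Natan's categories over $R$ [BN]. Their objects are direct sums of crossingless tangles in a disc, with grading shifts $x\{j\}$. Their morphisms are dotted cobordisms modulo the usual relations, including neck cutting. Morphisms $g$ of any quantum degree $|g|$ are allowed.

An oriented tangle $t$ with $p$ ends has a complex $[t]$. An oriented cobordism of tangles with Euler characteristic $\chi$ and $r$ dots induces a chain map of homological degree $0$ and quantum degree $\chi-p/2-2r$. Up to sign and homotopy, this map depends only on the isotopy class relative to the boundary. These constructions commute with planar composition. In particular, a diagram $N$ in an annulus defines a functor $x\mapsto Nx$, which inserts $x$ into the hole.

Let $N$ be a sum of shifted crossingless annular diagrams, with the same ends on both boundary circles. Define a graded $R$-module
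$$H(N)=\bigoplus_x \operatorname{Hom}(x,Nx)\Big/\bigl(N(g)\circ f-\zeta^{|g|}f\circ g\bigr),\tag{1}$$
where $g\colon x\to y$ and $f\colon y\to Nx$ are homogeneous. By (1), replacing $x$ with $x\{j\}$ multiplies the class of a morphism $x\to Nx$ by $\zeta^j$.

For a bounded complex $M$ of such diagrams with $M^i=0$ for $i>0$, put
$$H(M)=\operatorname{coker}\bigl(H(M^{-1})\to H(M^0)\bigr).$$
A chain map $f\colon C\to MC$, with $C$ bounded, has components $f_i\colon C^i\to M^0C^i$. Define
$$\operatorname{Tr}f=\sum_i(-1)^i[f_i]\in H(M).$$

**3.1. Lemma.** *Homotopic maps have equal traces. For chain maps $g\colon C\to C'$ and $f\colon C'\to MC$, we have $\operatorname{Tr}(M(g)\circ f)=\zeta^{|g|}\operatorname{Tr}(f\circ g)$.*

*Proof.* The second claim is (1), applied term by term. A null-homotopic map has components
$$f_i=\partial_Mh'_i+M^0(\partial_C)h_i+h_{i+1}\partial_C,$$
where $h'_i\colon C^i\to M^{-1}C^i$ and $h_i\colon C^i\to M^0C^{i-1}$. The first summand vanishes in $H(M)$. The others cancel in the alternating sum by (1), since $|\partial_C|=0$. ∎

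Regard $S^1=\mathbb R/\mathbb Z$ as time, and fix an open arc $J\subset S^1$. Let $L\subset T\times(-1,1)$ be an oriented link which is constant in time over $J$. Cutting its diagram at a time $s\in J$ gives an annular diagram $\tau$, drawn with time $s$ on the outer circle and time $s+1$ on the inner one. The signs of the full twists in §1 refer to this drawing. Call $L$ *admissible* if $[\tau]$ is homotopy equivalent to a complex $M$ in degrees $\le0$. For each admissible link, fix $M$ and an equivalence, and write $H(L)=H(M)$.

Let $S\subset W$ be an oriented surface, possibly dotted, with admissible boundary $L$. At a generic time $s\in J$ it cuts out a tangle $t_s\subset D^2\times[-1,1]$. The part of $S$ over $[s,s+1]$ is bounded by $t_s$, $\tau$ and a second copy of $t_s$. It is therefore a cobordism from $t_s$ to $\tau t_s$, and gives a chain map $f_s\colon[t_s]\to M[t_s]$. Put $\operatorname{Tr}S=\operatorname{Tr}f_s$. If $S$ has $r$ dots, the degree of $\operatorname{Tr}S$ is $\chi(S)-2r$.

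I write $\doteq$ for equality up to a factor $\pm\zeta^j$.

**3.2. Lemma.** *Up to such a factor, $\operatorname{Tr}S$ does not depend on $s$ and is invariant under isotopy of $S$ relative to $L$. Moving a dot through the cut multiplies $\operatorname{Tr}f_s$ by $\pm\zeta^{2}$ or $\pm\zeta^{-2}$, according to the direction.*

*Proof.* For $s<s'$ in $J$, let $g$ and $f$ be the maps given by the parts of $S$ over $[s,s']$ and $[s',s+1]$. Then $f_s\simeq\pm f\circ g$ and $f_{s'}\simeq\pm M(g)\circ f$, so Lemma 3.1 applies. Taking for $g$ a single dot gives the last claim.

At any moment of an isotopy, choose a generic $s$. At nearby moments $t_s$ changes by an isotopy, so up to sign and homotopy $f_s$ is conjugated by an equivalence of degree $0$. Hence the trace is locally constant up to $\doteq$. ∎

A *collar cobordism* is an oriented link cobordism $\Gamma$, possibly dotted, in a collar of $T\times[-1,1]$.

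**3.3. Lemma.** *A collar cobordism $\Gamma$ between admissible links $L$ and $L'$ defines a homogeneous $R$-linear map $\Psi_\Gamma\colon H(L)\to H(L')$ such that $\operatorname{Tr}(S\cup\Gamma)\doteq\Psi_\Gamma(\operatorname{Tr}S)$ for all $S$.*

*Proof.* At a generic time $s\in J$, the surface $\Gamma$ cuts out an annular tangle with complex $\beta$. The rest of $\Gamma$ gives a chain map $\gamma\colon\beta M\to M'\beta$.

Since $M^1=0$, any morphism $\varphi\colon x\to M^0x$ is a chain map $x\to Mx$. Put
$$\Psi_\Gamma(\varphi)=\operatorname{Tr}\bigl(\gamma_x\circ\beta(\varphi)\colon\ \beta x\to M'\beta x\bigr).$$
If $\varphi$ comes from $M^{-1}$, it is null-homotopic. So by Lemma 3.1, $\Psi_\Gamma$ vanishes on such $\varphi$ and respects (1).

If $S$ gives $f\colon C\to MC$, then $S\cup\Gamma$ gives $\gamma_C\circ\beta(f)$. The map $\gamma_C$ preserves the homological degree of the factor $C$. Hence only the components $f_i$ contribute to the trace, and it equals $\sum(-1)^i\Psi_\Gamma(f_i)$. ∎

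## 4. The trace across the 2-handles

Let $L_m\subset S^3$ be the closure of the positive full twist on $m\ge0$ strands, oriented so that the numbers of strands in the two directions differ by at most one. I use two facts about it. The first is proved in the Appendix.

**(A)** The complex of this oriented full twist is homotopy equivalent to a complex $D_m$ in degrees $\le0$. For even $m$, the terms $D_m^0$ and $D_m^{-1}$ are sums of shifted diagrams $a\bar a'$ without through-strands, where $a$ and $a'$ are crossingless matchings of $m$ points.

The second is the extreme case of a theorem of Ren [Re, Theorem 2.1], with the gradings shifted for our orientation. For even $m$, see also Stošić [St].

**(B)** Over $\mathbb Z$, we have $\mathrm{Kh}^{0,j}(L_m)=0$ for $j<-m$, and $\mathrm{Kh}^{0,-m}(L_m)\cong\mathbb Z$. The birth of a dotted disc, followed by the saddle $L_{m-2}\sqcup O\to L_m$ that creates two adjacent strands, induces an isomorphism $\mathrm{Kh}^{0,2-m}(L_{m-2})\to\mathrm{Kh}^{0,-m}(L_m)$.

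The cobordism in (B) adds a dotted annulus between two new, oppositely oriented strands.

Let $L=L_{m,m'}$ consist of $m$ parallel copies of $w$ and $m'$ parallel copies of $u$, in the framings of the handles. Here $m$ is even, $m'$ is odd, and each family is oriented as above. We take $w$ constant in time over $J$, and place $u$ and the full twist on $w$ away from $J$. By (A), $L$ is admissible.

A *standard surface* $S_L$ is a surface bounded by $L$, obtained from a dotted disc spanning a copy of $u$ by successively adding dotted annuli along $w$ and $u$ as in (B). One exists for every ordering of the orientations.

**4.1. Lemma.** *Let $P$ and $Q$ be crossingless annular diagrams that can be composed in both orders. There is a graded isomorphism $\kappa\colon H(PQ)\to H(QP)$. It commutes with morphisms of $Q$, and satisfies $\kappa\alpha=\zeta^{-|\alpha|}\alpha\kappa$ for morphisms $\alpha$ of $P$.*

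*Proof.* For $f\colon x\to Py$ and $g\colon y\to Qx$, write $\langle f,g\rangle=[P(g)\circ f]$. The module $H(PQ)$ is generated by these bilinear symbols, with the relations
$$\langle P(h)f,g\rangle=\langle f,gh\rangle,\qquad \langle f,Q(h)g\rangle=\zeta^{|h|}\langle fh,g\rangle .$$
Indeed, the first relation reduces the symbols to $\bigoplus_x\operatorname{Hom}(x,PQx)$, and the second is (1).

Put $\kappa\langle f,g\rangle=\zeta^{-|f|}\langle g,f\rangle$. This takes each of the two relations to the other one for $QP$, so $\kappa$ is an isomorphism. The formula also gives the naturality. ∎

**4.2. Lemma.** *The module $H(L_{m,m'})$ vanishes in degrees below $-m-m'$. Its part $G(L)$ of degree $-m-m'$ is free of rank one over $R$, and is generated by the trace of any standard surface.*

*Proof.* The copies of $u$ form a split diagram, which contributes a tensor factor to $M$. All complexes involved lie in degrees $\le0$, so this diagram contributes the tensor factor $\mathrm{Kh}^0(L_{m'})$ to $H(M)$. By (B), it suffices to show that the copies of $w$ contribute $R\otimes\mathrm{Kh}^0(L_m)$, with the dotted annuli corresponding to the dotted annuli.

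Let $N_d$ be the annular diagram of the $m$ copies of $w$, with the full twist replaced by $a\bar a'$. The cable is then interrupted by two turnbacks: $a$, attached to the outer circle, and $\bar a'$, attached to the inner one.

Write $N_d=P_dQ_d$, where $P_d$ consists of the turnback $a$ and radial arcs, and put $N_{d-1}=Q_dP_d$. This retracts the turnback $a$ once through the cut, and leaves $(d-1)m$ ends on each circle. Continue in the same way, with $N_j=P_jQ_j$ and $N_{j-1}=Q_jP_j$. Since $w$ is connected and crosses the cut $d$ times, the turnbacks meet after $d$ steps. Thus $N_0$ is the collection of circles $\bar a'a$, the planar closure of $a\bar a'$. We get a graded isomorphism
$$\kappa^d\colon H(N_d)\longrightarrow H(N_0)=\operatorname{Hom}(\varnothing,\bar a'a).$$

By neck cutting, a morphism between two diagrams of the form $a\bar a'$ is a sum of products $\alpha\otimes\alpha'$ of morphisms of the two turnbacks. By Lemma 4.1, $\kappa^d$ commutes with such a product up to the factor
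$$\zeta^{-d|\alpha|}=1 .$$
So $\kappa^d$ is natural. By (A), it identifies the cokernel defining $H$ with the cokernel of the planar closure of $D_m^{-1}\to D_m^0$. The latter is $R\otimes\mathrm{Kh}^0(L_m)$.

The dotted annuli along $w$ pair the strands by some matching $a$. Cut each annulus open at the full twist. This presents the annuli as long dotted discs, bounded by the cable with $a\bar a$ inserted, followed by a cobordism from $a\bar a$ to the full twist. That cobordism consists of Reidemeister moves and saddles near the twist, and gives a morphism $\iota\colon a\bar a\to D_m^0$. The dotted annuli of (B) have the same description, with the same $\iota$.

By naturality, it remains to treat the long discs. Their slice is $x_d$, where $x_j=P_j\cdots P_1\varnothing$. Their map is the identity on the $d$ copies of $a$, together with the dotted births $\varphi_0\colon\varnothing\to\bar aa$. In other words it is $\varphi_d$, where $\varphi_j=P_j(\varphi_{j-1})\colon x_j\to N_jx_j$. Since $[\varphi_j]=\langle\mathrm{id},\varphi_{j-1}\rangle$, we have $\kappa[\varphi_j]=[\varphi_{j-1}]$. Hence $\kappa^d[\varphi_d]=\varphi_0$, as required. ∎

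*Proof of Proposition 1.4.* Make $\Sigma$ transverse to the co-cores of the handles. After an isotopy, it meets the handles in $m$ and $m'$ parallel copies of their cores. Since $[\Sigma]=\pm[E]$, the algebraic numbers of these copies are $0$ and $\pm1$. So $\Sigma_0=\Sigma\cap W$ is bounded by a link $L=L_{m,m'}$, and $\chi(\Sigma_0)=-m-m'$. Therefore $\operatorname{Tr}\Sigma_0\in G(L)$. Define $z(\Sigma)$ by
$$R\cdot\operatorname{Tr}\Sigma_0=z(\Sigma)\,G(L).$$

A generic isotopy of $\Sigma$ changes $\Sigma_0$ by three kinds of moves (cf. [MN]).

1. *An isotopy relative to $L$.* This is covered by Lemma 3.2.

2. *A braiding of the intersection points in a co-core.* This adds a collar cobordism $\Gamma$ swept out by an isotopy from $L$ to a link $L'$ of the same form. Let $\Gamma'$ be the reverse cobordism. Then $S_L\cup\Gamma\cup\Gamma'$ is isotopic to $S_L$, so $\Psi_{\Gamma'}\Psi_\Gamma$ multiplies a generator of $G(L)$ by a unit. Hence $\Psi_\Gamma\colon G(L)\to G(L')$ is an isomorphism, and $z$ does not change.

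3. *The birth or death of a pair of intersection points.* A birth adds an annulus $A$ between two new adjacent strands, and joins it to $\Sigma_0$ by a tube. Denote a dot by $\bullet$. Neck cutting shows that the new trace is
$$\pm\operatorname{Tr}(\Sigma_0\sqcup A^\bullet)\pm\operatorname{Tr}(\Sigma_0^\bullet\sqcup A).$$
The degree of $\operatorname{Tr}\Sigma_0^\bullet$ is $-m-m'-2$, so it vanishes by Lemma 4.2. The second term then vanishes by Lemma 3.3. The first term is $\doteq\Psi_{A^\bullet}(\operatorname{Tr}\Sigma_0)$. Adding $A^\bullet$ takes a standard surface to a standard surface, so $\Psi_{A^\bullet}\colon G(L)\to G(L')$ is an isomorphism. Again $z$ does not change. ∎

## 5. The trace of a knotted torus

*Proof of Proposition 1.5.* By Proposition 1.4 we may change $\Phi$ by an isotopy. So assume that it is a product on the collar of $\partial X$ containing $\Theta_K$. Then $\Phi(F_K)$ is obtained by tubing together two surfaces: the sphere $S=\Phi(E)$, which avoids the collar, and the torus $\Theta=\Phi(\Theta_K)$, which lies in the collar near the knot $c'=\Phi(c)\subset\partial X$.

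We have $\partial X=\partial B_d\#S^3$. By general position, move $c'$ into $T\times(-1,1)$, away from the attaching regions and from the disc bounded by $u$. Its winding number $k$ along $S^1$ is prime to $d$, because $c'$ generates $\pi_1(X)$.

Put $S$ in standard position in the handles, and let $S_0=S\cap W$ and $L=\partial S_0$. We may assume that the tube lies in $W$, and that $\Theta$ lies in a thin collar of $T\times[-1,1]$ in which $S_0$ is a product. By neck cutting, the trace defining $z(\Phi(F_K))$ is
$$\pm\operatorname{Tr}(S_0^\bullet\sqcup\Theta)\pm\operatorname{Tr}(S_0\sqcup\Theta^\bullet)\in G(L).$$

In the second term, carry the dot once along $c'$. By Lemma 3.2, this term equals itself times $\pm\zeta^{\pm2k}$. The factor is not $1$, since $d\geq3$ is odd and $k$ is prime to $d$. As $G(L)$ is torsion-free, the second term vanishes.

The first term is $\doteq\Psi_\Gamma(\operatorname{Tr}S_0^\bullet)$, where $\Gamma=(L\times I)\sqcup\Theta$ and $\operatorname{Tr}S_0^\bullet\in G(L)$. The map $\Psi_\Gamma$ acts on $G(L)\cong R$ by a scalar. We compute this scalar on a standard surface $S_L$, chosen close to $w$ and to the disc bounded by $u$.

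Homotopic loops in a 4-manifold are isotopic. So we can move $\Theta$, in the complement of $S_L$, until its core is the closed braid formed by $|k|$ points rotating near the center of $D^2\times0$. Both framings of this core are realized by rotations in the plane of the diagram. The slice of $\Theta$ then consists of $|k|$ small copies of $K$ or of its mirror image, split from the slice of $S_L$. They are permuted cyclically by a planar isotopy.

The chain map is therefore the tensor product of the map for $S_L$ with the cyclic permutation of $C^{\otimes|k|}$, where $C$ is the Khovanov complex of one copy. Only the basis vectors $v\otimes\dots\otimes v$ contribute to the trace of the permutation. If $v$ has bidegree $(i,j)$, its contribution is
$$(-1)^{|k|i}(-1)^{(|k|-1)i}\zeta^{|k|j}=(-1)^i\zeta^{|k|j}.$$
So the scalar is the graded Euler characteristic of $C$ at $\zeta^{|k|}$. Up to $\doteq$, it equals
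$$(\zeta^k+\zeta^{-k})\,V_K(\zeta^{\pm2k}).$$

Since $d$ is odd, $\xi=\zeta^{\pm2k}$ is a primitive $d$-th root of unity, and $\zeta^k+\zeta^{-k}\doteq(\zeta^{4k}-1)/(\zeta^{2k}-1)$ is a unit of $R$. This proves the inclusion. If $\Phi=\mathrm{id}$, then $S_0^\bullet$ is a dotted disc spanning $u$. This is a standard surface, so the inclusion is an equality. ∎

**5.1. Lemma.** *If $\nu_d(K)=1$ for all odd $d\ge3$, then $V_K=1$.*

*Proof.* Write $V_K=\lambda t^r\prod(t-\alpha_i)$. The hypothesis and $V_K(1)=1$ give
$$|\lambda|^n\prod_i|\alpha_i^n-1|=1\qquad\text{for all odd }n.$$
In particular, no $\alpha_i$ is a root of unity of odd order. By equidistribution, there are $\varepsilon>0$ and infinitely many odd $n$ such that $|\alpha_i^n-1|\ge\varepsilon$ whenever $|\alpha_i|=1$. Letting $n$ grow gives $|\lambda|\prod\max(1,|\alpha_i|)=1$. By Kronecker's theorem, all the $\alpha_i$ are roots of unity.

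Suppose that one of them has order $2^ld$, with $d$ odd. Then the $d$-th cyclotomic polynomial divides $V_K$ modulo $2$. For $d=1$ this contradicts $V_K(1)=1$, and for $d\ge3$ it makes $\nu_d(K)$ even. So $V_K=t^r$, and the identity $V_K'(1)=0$ gives $r=0$. ∎

*Remark.* At $\zeta=1$ the factor contributed by the knot is $V_K(1)=1$, in agreement with [RZ]. The Jones polynomial of a knot also equals $1$ at cube roots of unity. So $d=5$ is the first case in which the method gives information.

## Appendix: The complex of a full twist

Fact (A) is known (cf. [Ro, St]), but a direct proof is short. Use the unnormalized complex, in which a resolution with $r$ one-smoothings has degree $r$. Say that a crossingless diagram on $m$ strands has $c$ cups if it has $m-2c$ through-strands.

I claim that the complex of the positive full twist $\delta_m$ is homotopy equivalent to one in which diagrams with $c$ cups occur only in degrees $\le2c(m-c)$.

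Argue by induction on $m$. We have $\delta_m=\Lambda_m(\delta_{m-1}\otimes1)$, where
$$\Lambda_m=\sigma_{m-1}\cdots\sigma_1\sigma_1\cdots\sigma_{m-1}$$
takes the last strand around the others. By the homological perturbation lemma, we may simplify $\Lambda_m(y\otimes1)$ separately for each term $y$ of the complex for $\delta_{m-1}$.

Let $y$ have $c$ cups, $t=m-1-2c$ through-strands, and degree $i\le2c(m-1-c)$. Pull its cups through $\Lambda_m$. This takes $2c$ Reidemeister II moves, each of which shifts the degree by one. What remains of $\Lambda_m$ is $\Lambda_{t+1}$, acting on the through-strands, with $2t$ crossings.

The identity resolution of $\Lambda_{t+1}$ gives a diagram with $c$ cups in degree $i+2c\le2c(m-c)$. Every other resolution gives at least $c+1$ cups, in degree at most
$$i+2c+2t\le2(c+1)(m-c-1).$$
Closed circles can be removed without changing homological degrees. The function $2c(m-c)$ increases for $c\le m/2$, so the claim follows.

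Now put $n=\lfloor m/2\rfloor$. With our orientation, $\delta_m$ has $2n(m-n)$ negative crossings, and normalization lowers all degrees by this number. So the normalized complex lies in degrees $\le0$. If $m=2n$, a diagram with through-strands has $c\le n-1$, and so lies in degree at most $2(n-1)(n+1)-2n^2=-2$. This proves (A).
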